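\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,tikz,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}
\newcommand{\pfstep}[1]{\medskip\noindent{\em Proof of Step #1:}}

\begin{document}

\title[Essential Laminations in Orderable $3$-manifolds]{Essential Laminations in $3$-manifolds with Left-Orderable Fundamental Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed, orientable, irreducible $3$-manifold with nontrivial left-orderable fundamental group contains an essential lamination. In the hyperbolic case, the leaves can be chosen to lift to least area planes.
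\end{abstract}

\maketitle

\section{Introduction}

A central problem in $3$-manifold topology is to construct codimension one objects from the fundamental group. Let $M$ be closed, orientable and irreducible. If $\pi_1(M)$ surjects onto $\mathbb Z$, then $M$ contains an incompressible surface. Such surfaces have least area representatives \cite{FHS}, and by \cite{Ga1}, $M$ also carries a co-orientable taut foliation.

Much less is known when $\mathbb Z$ is replaced by $\mathrm{Homeo}_+(\mathbb R)$. By \cite{BRW}, $\pi_1(M)$ acts nontrivially on the line, preserving orientation, exactly when it is nontrivial and left-orderable. The L-space conjecture \cite{BGW,Ju} predicts that this still forces a taut foliation. Incompressible surfaces and taut foliations are both examples of essential laminations \cite{GO}, so the conjecture contains the following question.

\begin{question}\label{ques}
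Does every closed, orientable, irreducible $3$-manifold with nontrivial left-orderable fundamental group contain an essential lamination?
\end{question}

The diagram shows the cases given by geometrization. The answer was known in the green cases. To our knowledge, it was open in the red one.

\begin{center}
\begin{tikzpicture}[level distance=1.2cm, sibling distance=4.4cm,
every node/.style={draw,rounded corners,align=center},
settled/.style={fill=green!20}, unsettled/.style={fill=red!20}]
\node{Left-orderable $\pi_1(M)$}
 child{node[settled]{Haken}}
 child{node{Non-Haken}
   child{node[settled]{Seifert fibered}}
   child{node{Hyperbolic}
      child{node[settled]{Heegaard genus $2$}}
      child{node[unsettled]{Heegaard genus $\geq 3$}}}};
\end{tikzpicture}
\end{center}

The Haken case is immediate. Boyer, Rolfsen and Wiest \cite{BRW} settled the Seifert fibered case, and Boyer and Clay \cite{BC} obtained taut foliations for graph manifolds. The closest earlier result is due to Li \cite{Li}, who built a taut foliation from a left order when the Heegaard genus is two. Dunfield \cite{Du} verified the L-space conjecture for a large collection of hyperbolic examples. Some hypothesis on the group is necessary, since Fenley \cite{Fe} found closed hyperbolic $3$-manifolds with no essential lamination.

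We answer Question \ref{ques} in full.

\begin{thm}\label{main}
Let $M$ be a closed, connected, orientable, irreducible $3$-manifold. If $\pi_1(M)$ is nontrivial and left-orderable, then $M$ contains an essential lamination.
\end{thm}

The hyperbolic case follows from an existence theorem for minimal surfaces.

\begin{thm}\label{geom}
Let $M$ be a closed, connected, orientable Riemannian $3$-manifold with nonpositive sectional curvature. If $\pi_1(M)$ is left-orderable, then $M$ contains an essential lamination whose leaves lift to least area planes in the universal cover.
\end{thm}

\noindent{\em Outline of the Proof:} We solve Plateau problems in larger and larger balls of the universal cover. The solutions could escape to infinity, and their limits could cross their own translates.

We take our approach to the first difficulty from Coskunuzer \cite{Co}. He builds convex and concave barriers in the ends of a hyperbolic $3$-manifold by shrinkwrapping \cite{CG}, and uses them to keep minimal surfaces from escaping. His obstacles are closed geodesics. Ours are the negative and positive cones of the order, which we shrinkwrap by repeatedly attaching least area disks. The main point is that this does not fill the universal cover. If it did, the order would cut $M$ into balls, each having one face with less area than the rest of its boundary. Summing over the balls gives a contradiction.

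The two cones thus give two barriers, and least area disks are trapped between them. The translates of a barrier are nested, and this removes the second difficulty.

\medskip

\noindent{\em Related Ideas:} The use of nested translates to get disjoint minimizers is familiar from the theory of plane-like minimizers \cite{CL}. Limit laminations of least area disks were developed by Gabai \cite{Ga2}. Ordering the cells of a cover by a left order and counting orbits appears in Mineyev's work \cite{Mi}. Our main step was suggested by the absence of drift for symmetric random walks on the line \cite{DKNP}.

\medskip

Section \ref{prelim} collects the background and defines our shrinkwrapping. Section \ref{mainsec} proves both theorems. Section \ref{final} explains what remains open. In particular, we do not obtain a taut foliation.

\section{Preliminaries}\label{prelim}

\subsection{Left Orders and Essential Laminations.}\

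\medskip

A {\em left order} on a group is a total order such that $g<h$ implies $kg<kh$. A left-orderable group is torsion free, and the reverse of a left order is a left order.

\begin{lem}\label{brw}\cite[Theorems 1.1 and 1.3]{BRW}
Let $M$ be a closed, connected, orientable, irreducible $3$-manifold.
\begin{enumerate}
\item If $\pi_1(M)$ has a nontrivial homomorphism to a left-orderable group, then it is left-orderable.
\item If $M$ is a Seifert fibered rational homology sphere and $\pi_1(M)$ is nontrivial and left-orderable, then $M$ has a foliation transverse to its Seifert fibers.
\end{enumerate}
\end{lem}

Let $\lambda\subset M$ be a nonempty lamination by surfaces, and let $V$ be the metric completion of a complementary region. For every $\eta>0$, $V$ is the union of a nonempty compact set and an $I$-bundle with fibers shorter than $\eta$, over a surface with compact boundary. A {\em monogon} is a closed disk minus a boundary point, properly embedded in $V$ with boundary in $\partial V$, whose end is a union of $I$-fibers.

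Following \cite{GO}, $\lambda$ is {\em essential} if its leaves are $\pi_1$-injective, no leaf is a sphere, and each $V$ is irreducible and end-incompressible. The last condition says that there are no monogons.

\subsection{Least Area Disks.}\

\medskip

Until the end of the proof of Theorem \ref{geom}, $M$ is closed, connected, orientable and nonpositively curved. We write $N$ for its universal cover and $G=\pi_1(M)$. A {\em round ball} is a closed metric ball in $N$. Round balls are strictly convex.

A {\em least area disk} is a smoothly embedded compact disk in $N$ with the least area among all Lipschitz maps of a disk with the same boundary. An injectively immersed complete plane is a {\em least area plane} if all of its compact subdisks have least area.

We use the following standard facts. The second and third come from the exchange and roundoff argument of Meeks and Yau.

\begin{lem}\label{my}\cite{Mo,MY,FHS}
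\begin{enumerate}
\item A smooth simple closed curve in the boundary of a round ball $B$ bounds a least area disk, properly embedded in $B$.
\item Let $E$ be a piecewise smooth subdisk of the interior of a least area disk. Any piecewise smooth, possibly branched, immersed disk spanning $\partial E$ either has image $E$ or has larger area than $E$.
\item If $D$ and $D'$ are least area disks, then every component of $D\cap D'$ meets $\partial D\cup\partial D'$.
\end{enumerate}
\end{lem}

A family of disks is in {\em general position} if any two or three of them meet transversally and no four have a common point.

\begin{lem}\label{genpos}[General Position]
Let $D_1,\dots,D_k$ be least area disks, and let $D_i'\subset\inte D_i$ be smooth subdisks. There are least area disks $D_i''$, arbitrarily $C^\infty$-close to $D_i'$, such that the family $\{gD_i''\}$, indexed by $G\times\{1,\dots,k\}$, is in general position.
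\end{lem}

\begin{proof}
Choose smooth disks $E_i\subset\inte D_i$ with $D_i'\subset\inte E_i$. Each $E_i$ is strictly stable. So every small smooth function $\varphi$ on $\partial E_i$ is the boundary value of a minimal normal graph $E_i(\varphi)$. The derivative of this graph at $\varphi=0$ is given by the Jacobi field with the prescribed boundary values. Let $D_i(\varphi)$ be the part of the graph over $D_i'$.

We claim that $D_i(\varphi)$ has least area for small $\varphi$. The Jacobi field with boundary value $1$ is positive. Hence the graphs $E_i(\varphi+s)$, for small constants $s$, foliate a fixed neighborhood of $D_i'$. Take a solution of the Plateau problem for $\partial D_i(\varphi)$. As $\varphi\to0$, these solutions subconverge uniformly to a solution for $\partial D_i'$, whose image is $D_i'$ by Lemma \ref{my}(2). So for small $\varphi$ the solution lies in the foliated neighborhood. By the maximum principle it lies in the leaf $E_i(\varphi)$, and the claim follows.

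Next, Jacobi fields on $E_i$ take arbitrary values at any distinct interior points $y_1,\dots,y_m$. Otherwise, a nontrivial combination of the Dirichlet Green's functions with these poles would have zero Cauchy data on $\partial E_i$. This contradicts unique continuation.

Suppose that $m\le4$ disks $g_jD'_{i_j}$ with distinct indices share a point $x$. Since $G$ acts freely, the points $g_j^{-1}x$ that belong to the same index $i_j$ are distinct. So the $m$ sheets can be moved independently in their normal directions at $x$. Modulo $G$, these configurations form a compact set, and a finite dimensional space of boundary values provides such motions for all of them. Parametric transversality now gives the lemma.
\end{proof}

\subsection{Limits of Least Area Disks.}\

\medskip

By Schoen's estimate \cite{Sc}, the second fundamental form of a least area disk is uniformly bounded at distance at least $1$ from its boundary. Let $D_i$ be least area disks whose boundaries leave every compact set, and let $x_i\in D_i$ converge. A subsequence of the pointed surfaces $(D_i,x_i)$ then converges smoothly to a complete immersed minimal surface. We call it a {\em limit surface}.

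Two surfaces, possibly equal, {\em cross} if they pass through one point with different tangent planes. The next lemma uses the arguments of \cite[Section 3]{Ga2}. We include a proof in the form we need.

\begin{lem}\label{limit}[Limit Laminations]
Let $\PP$ be a nonempty $G$-invariant family of limit surfaces in which no two members cross. Then the closure of their union is a lamination by least area planes, and it projects to an essential lamination of $M$.
\end{lem}

\begin{proof}
Add to $\PP$ all pointed limits of its members. These are limit surfaces by a diagonal argument. There are still no crossings, since a crossing persists under smooth approximation. Two distinct minimal sheets that touch must cross nearby. So the union of $\PP$ is a closed set made of disjoint minimal leaves with bounded curvature. It is therefore a lamination \cite[Appendix B]{CM}, and each $P\in\PP$ covers a leaf $L$.

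Let $P$ be the limit of $(D_i,x_i)$. Let $B$ be a round ball centered at $\lim x_i$ and transverse to all these surfaces. For large $i$, each component of $D_i\cap B$ is a disk, by convexity. Its boundary is a simple closed curve in $\partial B$, so its area is at most $\area(\partial B)$. Applying this to a larger ball and using the curvature bound, we see that these disks have bounded intrinsic diameter.

It follows that $P$ is exhausted by smooth limits of least area disks. So $P$ is an unbounded plane, and the components of the preimage of any round ball in $P$ are compact. In particular, each loop in $L$ has a power that lifts to a loop in $P$. Since $L$ is noncompact, $\pi_1(L)$ is torsion free. Hence $P=L$, and $L$ is a least area plane.

Let $\lambda$ be the projected lamination. Its leaves lift to planes, so they are $\pi_1$-injective and are not spheres. A sphere in $M-\lambda$ bounds a ball in $M$. This ball contains no leaf, because the lifted leaves are unbounded. So the complementary regions are irreducible.

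It remains to exclude monogons, which we do by an area comparison as in \cite{HS}. Suppose that a complementary region contains one. Its end lies in a noncompact component $J\to F$ of the $I$-bundle with fibers shorter than $\eta$. Give $F$ the metric of the middle surface of $J$. For small $\eta$, this metric has bounded geometry away from $\partial F$, uniformly in $\eta$. Take a geodesic ray that realizes the distance from $\partial F$ and discard an initial segment. The ray then has a properly embedded strip neighborhood $Q$ of width $w$, where $w>0$ is independent of $\eta$.

Lift $J$ and the monogon to $N$. The boundary of the monogon is connected, so the whole horizontal boundary of the lift of $J$ lies in one boundary plane $L$ of the lifted region. Over a lift of $Q$ we obtain two disjoint proper strips $Q^\pm\subset L$. The $I$-fibers identify them by a map that reverses the orientation of $L$. Join their initial edges by a compact band in $L$, otherwise disjoint from them.

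Let $\Omega_\ell$ be the embedded disk formed by the band and the first $\ell$ units of both strips. It has area at least $cw\ell$. Its boundary also spans a singular disk consisting of the $I$-fibers over three sides of the truncated strip, together with two disks that do not depend on $\ell$. This competitor has area at most $C\eta(\ell+w)+C'$, with $c$ and $C$ independent of $\eta$ and $\ell$. For $\eta$ small and $\ell$ large, this contradicts the least area property of $L$.
\end{proof}

\subsection{Shrinkwrapping.}\

\medskip

The shrinkwrapping of \cite{CG} tightens a closed surface around closed geodesics. Our obstacles are unbounded open sets, so we shrinkwrap by attaching one compact piece at a time.

\begin{defn}
A {\em block} is a piecewise smooth compact $3$-ball $Y\subset N$, together with finitely many disjoint least area disks in $\partial Y$, called its {\em lids}. The closure of the rest of $\partial Y$ is its {\em base}.

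For an open set $U\subset N$, let $U_0=U$. Let $U_{j+1}$ be the union of $U_j$ and the interiors of all blocks with base in $U_j$. The {\em shrinkwrapping} of $U$ is the open set $\W(U)=\bigcup_jU_j$.
\end{defn}

The operation $\W$ preserves inclusions and commutes with $G$. Since bases are compact, $\W(U)$ contains the interior of every block with base in $\W(U)$.

The basic example is the following. Let $B$ be a round ball and $S\subset\partial B$ a compact smooth subsurface. Span the components of $\partial S$ by least area disks. They are disjoint by Lemma \ref{my}(3), and they cut $B$ into blocks. We write $Y(B,S)$ for the union of those blocks whose bases are components of $S$.

\begin{lem}\label{wrap}
Let $U\subset N$ be open.
\begin{enumerate}
\item If $K\subset\W(U)$ is compact, there are blocks $Y_1,\dots,Y_k$ such that $K\subset U\cup\bigcup_i\inte Y_i$ and the base of each $Y_i$ lies in $U\cup\bigcup_{j<i}\inte Y_j$.
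\item If $S\subset\W(U)\cap\partial B$, then $Y(B,S)\subset\W(U)$, for any choice of lids.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), $K$ lies in some $U_j$. It is covered by $U_{j-1}$ and the interiors of finitely many blocks with bases in $U_{j-1}$. Apply induction on $j$ to those bases and to the part of $K$ outside those interiors.

For (2), choose $S'\subset\W(U)\cap\partial B$ with $S\subset\inte S'$. By Lemma \ref{my}(3), the lids of $Y(B,S')$ miss the lids of $Y(B,S)$. Their boundaries lie outside $Y(B,S)$, so they miss $Y(B,S)$ altogether. Thus each point of $Y(B,S)$ lies in $S'$ or in the interior of a block of $Y(B,S')$. Both are contained in $\W(U)$.
\end{proof}

\section{The Main Result}\label{mainsec}

We first name the structure that would arise if a shrinkwrapping filled $N$.

\begin{defn}
A {\em wall system} is a $G$-invariant family of embedded closed disks with corners in $N$, called {\em faces}, with finitely many orbits and a $G$-invariant total order, satisfying the following conditions.
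\begin{itemize}
\item[(W1)] There is a $G$-invariant family of least area disks, in general position and with finitely many orbits, such that each face lies in the interior of one of them. Faces in the same disk are disjoint.
\item[(W2)] The boundary of each face lies in the union of the earlier faces, and its interior misses the earlier faces.
\item[(W3)] Every component of the complement of the union of the faces is bounded.
\end{itemize}
\end{defn}

The order need not be a well-order. However, each compact set meets only finitely many faces, so among these there is a first and a last.

\medskip

\noindent{\bf Theorem \ref{geom}.} {\em If $M$ is closed, connected, orientable and nonpositively curved, and $G=\pi_1(M)$ is left-orderable, then $M$ contains an essential lamination whose leaves lift to least area planes.}

\medskip

\noindent{\em Outline of the Proof:} Steps 1 and 2 show that the shrinkwrapping of the negative cone is a proper subset of $N$. Step 3 traps least area disks between the shrinkwrappings of the two cones. Step 4 shows that the limits of these disks do not cross their translates.

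\begin{proof}
Fix a left order on $G$ and a bounded open set $O\subset N$ whose translates cover $N$. Define
$$U^-=\bigcup_{g<1}gO,\qquad U^+=\bigcup_{g>1}gO.$$

\step{1} If $\overline O\subset\W(U^-)$, then a wall system exists.

\pfstep{1} Let $Y_1,\dots,Y_k$ be the blocks given by Lemma \ref{wrap}(1) for $K=\overline O$. Order the pairs $\alpha=(g,i)\in G\times\{1,\dots,k\}$ lexicographically, and put $Y_\alpha=gY_i$. This order is $G$-invariant, and the family is locally finite.

For $x\in N$, let $g(x)$ be the least of the finitely many $g$ with $x\in gO$. Then $x\notin g(x)U^-$, so $x\in\inte(g(x)Y_i)$ for some $i$. If $x\in U^-$, then $g(x)<1$. Hence:
\begin{itemize}
\item[(a)] the interiors of the blocks $Y_\alpha$ cover $N$;
\item[(b)] the base of each $Y_\alpha$ is covered by the interiors of earlier blocks.
\end{itemize}
By compactness, these properties survive small perturbations of $Y_1,\dots,Y_k$. Transfer a thin collar of each lid to the base, and then apply Lemma \ref{genpos}. We may thus assume that all the lids are in general position.

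Let $X_\alpha=\bigcup_{\beta<\alpha}Y_\beta$. By (b), the base of $Y_\alpha$ and the bases of all earlier blocks lie in $\inte X_\alpha$. So near any point of its frontier, $X_\alpha$ is a union of half-spaces bounded by lids. If $D$ is a lid of $Y_\alpha$, then $D\cap X_\alpha$ is a compact surface with corners containing a neighborhood of $\partial D$.

We claim that $D\cap X_\alpha$ is connected. Suppose that $I$ is a component that misses $\partial D$. Let $Y_\beta$ be the first block that meets $I$. By (b), the base of $Y_\beta$ misses $I$. Thus $I\cap Y_\beta$ is a nonempty compact subsurface of $\inte D$. Its boundary consists of closed curves in which $D$ meets the interiors of lids of $Y_\beta$. This contradicts Lemma \ref{my}(3), and proves the claim.

The closures of the components of $D-X_\alpha$ are therefore disjoint closed disks in $\inte D$. These disks, for all $\alpha$ and all lids $D$ of $Y_\alpha$, are our faces. Order them by $\alpha$, and break ties in any $G$-invariant way. Then (W1) holds.

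Let $x$ be a frontier point of $X_\alpha$, and let $Y_\beta$ be the first block containing $x$. Then $\beta<\alpha$, and $x$ lies on a lid of $Y_\beta$ and outside $X_\beta$. So the frontier of $X_\alpha$ is contained in faces of earlier blocks. This gives (W2).

Finally, a point lying on no face belongs to $\inte Y_\alpha-X_\alpha$, where $Y_\alpha$ is the first block containing it. This bounded open set has its frontier in the union of the faces. This gives (W3). \hfill$\Box$

\step{2} There is no wall system.

\pfstep{2} Suppose that there is one, and take one with the fewest orbits of faces. Call the components in (W3) {\em cells}. By (W2), the open faces and the cells partition $N$.

Near any point there are at most three faces. They lie in transverse disks, and each ends on the earlier ones. Hence the metric completion $\widehat Z$ of a cell $Z$ is a compact $3$-manifold with corners. Since $G$ is torsion free, it acts freely on the faces and on the cells. Let $n_F$ and $n_C$ be the numbers of orbits of faces and of cells. Both are finite, and both are positive by (W3). All sums below run over orbit representatives.

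\medskip

\noindent{\em The last face of a cell.} Say that a face {\em borders} $Z$ if its interior meets $\overline Z$. Let $f_Z$ be the last face that borders $Z$, and choose a side of $f_Z$ on which $Z$ appears. No later face meets the interior of $f_Z$ from this side. Otherwise, we could move along this side from a point next to $Z$ until we first reach a later face, and that face would border $Z$. So $Z$ occupies this entire side of $f_Z$.

Suppose that a face $f$ has cells $Z_1$ and $Z_2$ on its two sides, possibly equal, with $f_{Z_1}=f_{Z_2}=f$. Delete the orbit of $f$. No later face meets the interior of $f$, so (W2) still holds. The only cells bordered by $gf$ are $gZ_1$ and $gZ_2$, whose last face is $gf$. Hence no translate of $f$ other than $f$ borders $Z_1$ or $Z_2$. The new cells are thus the translates of the bounded set $Z_1\cup\inte f\cup Z_2$, so (W3) still holds. This contradicts minimality.

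We conclude that $Z$ lies on only one side of $f_Z$, and that the equivariant map $Z\mapsto f_Z$ is injective. In particular,
\begin{equation}\label{count}
n_C\le n_F.
\end{equation}

\medskip

\noindent{\em Euler characteristic.} The union of the faces has no bounded component. Indeed, such a component would have a first face, contrary to (W2). It follows that $N-Z$ has no bounded component, for every cell $Z$. By Alexander duality, $H_2(Z)=0$, and so
$$\chi(\widehat Z)=1-b_1(Z)\le1.$$

The open faces and the cells project injectively to $M$ and partition it. The compactly supported Euler characteristic of an open face is $1$, and that of a cell $Z$ is $-\chi(\widehat Z)$. Since $\chi(M)=0$, we get
$$n_F=\sum_Z\chi(\widehat Z)\le n_C.$$
Together with \eqref{count}, this has two consequences. The map $Z\mapsto f_Z$ is a bijection. Also, every cell has $b_1(Z)=0$ and $\chi(\widehat Z)=1$, so $\partial\widehat Z$ is a sphere.

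\medskip

\noindent{\em Area.} The face $f_Z$ is a disk in the sphere $\partial\widehat Z$. The complementary disk is piecewise smoothly immersed in $N$, spans $\partial f_Z$, and lies in other faces. By Lemma \ref{my}(2), its area is strictly greater than that of $f_Z$. Thus
$$\area(\partial\widehat Z)>2\area(f_Z).$$
On the other hand, the boundaries of the cells cover each side of each face exactly once, up to measure zero. Therefore
$$2\sum_f\area(f)=\sum_Z\area(\partial\widehat Z)>2\sum_Z\area(f_Z)=2\sum_f\area(f).$$
This is a contradiction. \hfill$\Box$

\medskip

By Steps 1 and 2, $\W(U^-)\ne N$. Reversing the order gives $\W(U^+)\neq N$. Fix $t\in G$ with $t>1$, and define the two barriers
$$W^+=\W(U^+),\qquad W^-=\W(tU^-)=t\,\W(U^-).$$
Since $tU^-=\bigcup_{g<t}gO$ and $gU^+=\bigcup_{h>g}hO$, we have
\begin{equation}\label{barriers}
W^\pm\ne N,\qquad W^+\cup W^-=N,\qquad W^+\subset gW^+\ \text{ for all } g\le1.
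\end{equation}

Choose points $x^\pm\notin W^\pm$, and let $\sigma$ be the geodesic segment between them. Let $B_n$ be concentric round balls that exhaust $N$ and contain $\sigma$ in their interiors. The compact set $\partial B_n-W^-$ lies in $W^+$. So for each $n$ we can choose compact smooth subsurfaces
$$S_{n,1}\subset S_{n,2}\subset\dots\subset W^+\cap\partial B_n$$
whose interiors contain $\partial B_n-W^-$ and exhaust $W^+\cap\partial B_n$. Let $\D_{n,k}$ be the union of the lids of $Y(B_n,S_{n,k})$.

\step{3} Every $\D_{n,k}$ meets $\sigma$.

\pfstep{3} Let $S=S_{n,k}$, and let $S'$ be the closure of $\partial B_n-S$. Then $S\subset W^+$ and $S'\subset W^-$. The disks of $\D_{n,k}$ divide $B_n$ into $Y(B_n,S)$ and $Y(B_n,S')$. By Lemma \ref{wrap}(2),
$$Y(B_n,S)\subset W^+,\qquad Y(B_n,S')\subset W^-.$$
So $x^+$ is not in the first set, and $x^-$ is not in the second. Hence $\sigma$ passes from one to the other, and meets a lid. \hfill$\Box$

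\medskip

Let $\T_{n,k}$ be the set of tangent planes of $\D_{n,k}$, regarded as a compact subset of the bundle of $2$-planes over $N$. For each $n$, pass to a subsequence in $k$ so that $\T_{n,k}$ converges to a set $\T_n$ in the Hausdorff topology. Then pass to a subsequence in $n$ so that $\T_n$ converges locally to a closed set $\T$. By Step 3, $\T$ is nonempty.

The set $\T$ is also the limit of a diagonal sequence $\T_{n,k(n)}$. By the curvature estimate, it is therefore the set of tangent planes of a family $\PP_0$ of limit surfaces.

\step{4} For every $g\in G$, no member of $\PP_0$ crosses a member of $g\PP_0$.

\pfstep{4} The statements for $g$ and $g^{-1}$ are equivalent, so we may assume that $g\le1$. Suppose that $\pi\in\T$ and $\pi'\in g\T$ are different planes at the same point $x$. By the curvature estimate, they have neighborhoods $\mathcal U$ and $\mathcal U'$ with the following property. Two least area disks must intersect if their boundaries are at distance at least $2$ from $x$ and they have tangent planes in $\mathcal U$ and $\mathcal U'$, respectively.

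Choose $m$ so that $g\T_m$ meets $\mathcal U'$ and $gB_m$ contains the $2$-neighborhood of $x$. Next choose $n$ so that $\T_n$ meets $\mathcal U$ and $gB_m\subset\inte B_n$. Then choose $k$ so that $\T_{n,k}$ meets $\mathcal U$. For all large $l$, the set $g\T_{m,l}$ meets $\mathcal U'$. Hence
\begin{equation}\label{meet}
\D_{n,k}\cap g\D_{m,l}\neq\emptyset\quad\text{for all large } l.
\end{equation}

By Lemma \ref{wrap}(2) and \eqref{barriers}, we have $\D_{n,k}\subset W^+\subset gW^+$. So the compact set $\D_{n,k}\cap g\,\partial B_m$ lies in the interior of $gS_{m,l}$ for large $l$. For such $l$, the boundary of $g\D_{m,l}$ misses $\D_{n,k}$. The boundary of $\D_{n,k}$ lies in $\partial B_n$, so it misses $g\D_{m,l}$. By Lemma \ref{my}(3), the two families of disks are disjoint. This contradicts \eqref{meet}. \hfill$\Box$

\medskip

By Step 4, $\PP=\bigcup_{g\in G}g\PP_0$ is a nonempty $G$-invariant family of limit surfaces in which no two members cross. Lemma \ref{limit} completes the proof.
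\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $M$ is Haken, an incompressible surface is an essential lamination. Otherwise $M$ is a rational homology sphere with no incompressible torus. By Perelman's geometrization theorem \cite{BBB}, $M$ is then Seifert fibered or hyperbolic.

In the first case, Lemma \ref{brw}(2) gives a foliation transverse to the Seifert fibers. Every leaf meets a closed transversal, so the foliation is taut. Since $M$ is irreducible, it is an essential lamination \cite{GO}. In the second case, Theorem \ref{geom} applies.
\end{proof}

\begin{rmk}
The order was used twice. In Step 1, it tells us which of two overlapping blocks comes first, in a way that descends to $M$. In Step 4, it makes the translates of $W^+$ nested. We did not need an invariant measure on the line, and our lamination is not claimed to have a transverse measure.
\end{rmk}

\section{Final Remarks}\label{final}

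\subsection{Actions on the Line.}\

\medskip

The group $\mathrm{Homeo}_+(\mathbb R)$ is left-orderable. So Theorem \ref{main} and Lemma \ref{brw}(1) give the following.

\begin{cor}
If a closed, connected, orientable, irreducible $3$-manifold contains no essential lamination, then every orientation preserving action of its fundamental group on $\mathbb R$ is trivial.
\end{cor}

\subsection{Taut Foliations.}\

\medskip

The L-space conjecture asks for a co-orientable taut foliation, and our argument does not produce one. Two things are missing.

\medskip

\noindent$\diamond$ {\bf Co-orientation:} The disks of $\D_{n,k}$ are co-oriented by the blocks they bound. However, least area disks need not minimize area among surfaces of higher genus. We therefore cannot exclude two sheets with opposite co-orientations converging to one leaf.

\medskip

\noindent$\diamond$ {\bf Complementary Regions:} To fill in the lamination by the methods of \cite{Ga1}, one would want the compact parts of its complementary regions to be taut sutured manifolds. Incompressibility of the leaves does not give this.

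\subsection{Least Area Laminations.}\

\medskip

By \cite{CD}, a hyperbolic integer homology sphere with a taut foliation has left-orderable fundamental group. Theorem \ref{geom} then shows that it contains a least area lamination in its hyperbolic metric. This suggests a more general problem.

\begin{question}
If a closed $3$-manifold contains an essential lamination, does it contain one with least area leaves for every Riemannian metric?
\end{question}

Our proof relies on a total order on the translates of a barrier, and on large convex balls in the universal cover. A general answer would need a substitute for both.

\end{document}
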